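\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{Terminal Fano varieties with large Cartier index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\text{\bf Z}}
\def\Q{\text{\bf Q}}
\def\R{\text{\bf R}}
\def\C{\text{\bf C}}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\maketitle

The {\it Cartier index} of a Fano variety $X$, also called its Gorenstein
index, is the least positive integer $r$ such that $rK_X$ is Cartier.
Birkar proved the Borisov--Alexeev--Borisov conjecture: for given $n$ and
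$\epsilon>0$, the complex Fano $n$-folds with $\epsilon$-lc singularities
form a bounded family \cite[Theorem 1.1]{Birkar}. Thus their Cartier indices
are bounded, and they embed in projective space with bounded degree.
The effective form of the problem asks how these two bounds
depend on $n$ and $\epsilon$. The main case is that of
$\Q$-factorial terminal Fano varieties of Picard number one, which
are among the end products of the minimal model program.

In dimension 3, a terminal Fano variety has Cartier index at most 840
\cite[Proposition 2.4]{CJ}. In high dimensions, the extreme examples
in the literature are doubly exponential in $n$.
Esser, Totaro, and Wang found terminal Fano varieties with doubly
exponentially small volume \cite{ETW}, and Wang found some with
doubly exponentially large Fano index \cite{Wang}. There are also sharp
doubly exponential upper bounds for the volume of canonical toric
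Fano varieties \cite{BKN} and for the Fano index of canonical weighted
projective spaces \cite{Liu}. One may therefore ask whether the boundedness
theorem itself holds with doubly exponential constants.
We show that it does not (Theorem \ref{terminal}).

\begin{theorem}
\label{intro}
For each $n\geq 8$, there is a $\Q$-factorial terminal Fano $n$-fold $X$
of Picard number one whose Cartier index is greater than
$$2^{2^{2^{n-6}}}.$$
The degree of $X$ in every projective embedding is also greater than this
number.
\end{theorem}

For example, we find a Fano 9-fold of this kind with Cartier index greater
than $10^{386}$. We know of no earlier lower bound that grows faster than
doubly exponentially, even among canonical Fano varieties of any Picard
number.

There is a parallel question about $\epsilon$. In each dimension,
Bie, Du, and Yu bounded the anticanonical volume of $\epsilon$-lc Fano
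varieties by a polynomial in $1/\epsilon$ \cite[Theorem 1.1]{BDY}.
For surfaces of Picard number one, Bie gave a polynomial bound
for the Cartier index as well \cite[Proposition 4.4]{Bie}.
That fails in dimension 3. We construct $\Q$-factorial $\epsilon$-lc Fano
3-folds of Picard number one whose Cartier index and projective degrees
are at least exponential in $1/\sqrt{\epsilon}$ (Theorem \ref{threefold}).

The local indices of the varieties in Theorem \ref{intro} are only doubly
exponential, but they take doubly exponentially many different values.
We start from a Gorenstein singularity of dimension 4 with a
$G_m$-action that has many different stabilizers. Its class group is large,
but an involution acts on that group by $-1$, and so the quotient is
$\Q$-factorial. To make the singularities terminal, we adjoin variables
whose degrees come from Sylvester's sequence. That choice of degrees
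goes back to Zaks, Perles, and Wills \cite{ZPW}, and we use it as
in Kasprzyk's terminal weighted projective spaces \cite{Kasprzyk}.

We do not prove a matching upper bound for all terminal Fano varieties.
For canonical toric Fano varieties, the last section
gives triply exponential bounds on the largest Cartier index
from both sides (Theorem \ref{toric}).

\section{Background on quotients of cones}
\label{background}

We work over $\C$ and follow the terminology of \cite{KM}. Write $a(E,X)$
for the {\it log} discrepancy of a prime divisor $E$ over $X$. Thus $X$ is
terminal if $a(E,X)>1$ for all exceptional $E$, and $\epsilon$-lc if
$a(E,X)\geq\epsilon$ for all $E$. Write $\{t\}$ for the fractional
part of a real number $t$.

Let $S=\bigoplus_{m\geq 0}S_m$ be a finitely generated normal graded domain
of dimension $n+1$ with $S_0=\C$, and let $\iota$ be a graded involution
of $S$. The group $G=G_m\times\{1,\iota\}$ acts on $U=\Spec S-\{0\}$,
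with quotient $X=\Proj S^{\iota}$. We make two assumptions throughout
this section.

\begin{enumerate}
\item[(A)] There are elements $y_0,y_1\in S_1^{\iota}$ whose common zero
locus has codimension 2, and $U$ is smooth outside that locus.
The fixed locus of $\iota$ has codimension at least $\kappa$,
where $\kappa\geq 2$.
\item[(B)] The canonical module of $S$ is freely generated by a form
$\Omega$ which is homogeneous of degree $q>0$ and satisfies
$\iota^*\Omega=\pm\Omega$.
\end{enumerate}

By (A), $G$ acts freely outside a subset of codimension at least 2.
So Weil divisors on $X$ correspond to $G$-invariant Weil divisors on $U$.
Let $O(m)$ be the divisor on $X$ corresponding to $m\dv(y_0)$. Then $O(1)$
is $\Q$-Cartier and ample, and $H^0(X,O(m))=S_m^{\iota}$. In particular,
if $S^{\iota}$ contains algebraically independent homogeneous elements
of degrees $1,d_1,\ldots,d_n$, then counting monomials gives
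\begin{equation}
\label{volume}
O(1)^n\geq \frac{1}{d_1\cdots d_n}.
\end{equation}
Contract $\Omega/y_0^q$ with the Euler vector field. The square
of the resulting $n$-form descends to $X$, which shows that
$2K_X\sim O(-2q)$. Hence $-K_X$ is $\Q$-Cartier and ample.

\begin{lemma}
\label{divisors}
Suppose that $\Gamma+\iota^*\Gamma$ is principal for every Weil
divisor $\Gamma$ on $\Spec S$. Then every Weil divisor $H$ on $X$ satisfies
$4H\sim O(2m)$ for a unique integer $m$. Thus $X$ is $\Q$-factorial
of Picard number one. If $H$ is Cartier and the subgroup
$\mu_h\subset G_m$ fixes a point of $U$, then $h$ divides $m$.
In particular, $h$ divides $2qr$, where $r$ is the Cartier index of $X$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the $G$-invariant divisor corresponding to $H$. Then
$2\Gamma=\dv(f)$ for a rational function $f$. The units of $S$ are
constant, so $G$ acts on $f$ by a character. That is, $f$ is homogeneous
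of some degree $m$, and $\iota^*f=\pm f$. The function $f^2/y_0^{2m}$ descends
to $X$, and so $4H\sim O(2m)$. Uniqueness holds because $O(1)$ is ample.

Suppose that $\mu_h$ fixes $p\in U$ and that $H$ has a local equation
$\gamma$ at the image of $p$. Then $f/\gamma^2$ is homogeneous of degree $m$
and is a unit at $p$. Evaluating at $p$ gives $\zeta^m=1$ for all
$\zeta\in\mu_h$. For the last statement, take $H=-rK_X$, so that $m=2qr$.
\end{proof}

The next lemma is a variant of the Reid--Tai criterion which allows
$U$ to be singular. By a {\it logarithmic form} we mean
a wedge product of forms $\dlog\psi=d\psi/\psi$, for rational functions
$\psi$. Such a form has at most a simple pole along any prime divisor
on any normal birational model.

\begin{lemma}
\label{discrepancy}
Let $f_1=y_0,f_2=y_1,f_3,\ldots,f_k$ be homogeneous elements of $S^{\iota}$.
Suppose that $\Omega$ is the product of $f_1\cdots f_k$, an element of $S$,
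and a logarithmic form. Then each exceptional divisor $E$ over $X$
satisfies one of the following.

(1) $a(E,X)\geq\min(2,\kappa/2)$.

(2) There is a number $0<t<1$ such that $(e^{2\pi \sqrt{-1}t},1)$ or
$(e^{2\pi \sqrt{-1}t},\iota)$ fixes a point of $U$, and
$a(E,X)\geq \sum_{l=1}^k\{t\deg f_l\}$.
\end{lemma}

\begin{proof}
Choose $f\in S_d^{\iota}$ with $d>0$ such that the center of $E$ meets
$X_f=\{f\neq 0\}$, and let $Y=\{f=1\}\subset U$. The action map
$G_m\times Y\to U_f$ is a $\mu_d$-torsor, so $Y$ is normal. We have
$X_f=Y/(\mu_d\times\{1,\iota\})$, and $Y\to X_f$ is \'etale in codimension 1.

Let $F$ be a prime divisor over $Y$ lying above $E$, with center
$Z\subset Y$ and ramification index $b$. Then $a(E,X)=a(F,Y)/b$
\cite[proof of Proposition 5.20]{KM}. The inertia group of $F$
is cyclic of order $b$ and fixes $Z$ pointwise. Let $g$ be the generator
which multiplies a uniformizer by $e^{2\pi\sqrt{-1}/b}$, to first order.
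Write the $G_m$-component of $g$ as $e^{2\pi\sqrt{-1}t}$ with $0\leq t<1$.
Computing the action of $g$ on $f_l$ in two ways, we find that the
nonnegative numbers $v_l=\ord_F(f_l)/b$ satisfy
$$v_l\equiv t\deg f_l\pmod{\Z}.$$

The pullback of $\Omega$ generates the canonical sheaf of $G_m\times Y$. So
$$a(F,Y)=1+\ord_{G_m\times F}(\Omega)\geq \sum_l\ord_F(f_l),$$
by the bound on the poles of a logarithmic form. Therefore
$a(E,X)\geq\sum_l v_l$. This proves (2) if $t\neq 0$.

Suppose that $t=0$, so that each $v_l$ is an integer. If $y_0$ and $y_1$ both
vanish on $Z$, then $a(E,X)\geq v_1+v_2\geq 2$. Otherwise $Y$ is smooth at the
generic point of $Z$, and so $a(F,Y)$ is at least the codimension of $Z$.
If $g=1$, then $b=1$, and that codimension is at least 2 because $E$ is
exceptional. If $g=\iota$, then $b=2$ and the codimension is at least
$\kappa$. In each case (1) holds.
\end{proof}

\section{A graded ring with many stabilizers}
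\label{ring}

Fix a positive integer $N$, and let $D=2N(2N+1)$. For $-N\leq i\leq N$,
define a linear form on $M=\Z^2$ by $\alpha_i(a,b)=b-ia$. Its kernel is
spanned by $\rho_i=(1,i)$. The lines $\alpha_i=0$ cut $\R^2$ into closed cones,
which we call {\it chambers}. Each chamber is spanned by two of the vectors
$\pm\rho_i$. Let $\varphi(\lambda)=\sum_{i}|\alpha_i(\lambda)|$, and set
$$h_i=\varphi(\pm\rho_i)=i^2+N(N+1)\leq D/2.$$

Let $A=\C[y_0,y_1]$, and let $g_i=y_0^2+(N+1+i)y_1^2$ for $-N\leq i\leq N$.
The product of these quadratic forms has no repeated factor.
Write $\chi^{\lambda}$ for the monomials in the Laurent polynomial ring $A[M]$.

\begin{definition}
Let $R\subset A[M]$ be the free $A$-module with basis
$$e_{\lambda}=\chi^{\lambda}\prod_i g_i^{\max(0,-\alpha_i(\lambda))},
\qquad \lambda\in M.$$
Grade it by $\deg y_0=\deg y_1=1$ and $\deg e_{\lambda}=\varphi(\lambda)$.
Let $\iota$ be the $A$-linear map with $\iota(e_{\lambda})=e_{-\lambda}$.
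\end{definition}

We have
\begin{equation}
\label{product}
e_{\lambda}e_{\mu}=e_{\lambda+\mu}\prod_i
g_i^{(|\alpha_i(\lambda)|+|\alpha_i(\mu)|-|\alpha_i(\lambda+\mu)|)/2}.
\end{equation}
It follows that $R$ is a graded domain with $R_0=\C$, and that
$\iota$ is a graded ring automorphism. Multiplication rules of this shape are
familiar from hypertoric varieties and abelian Coulomb branches
\cite[section 4]{BFN}. We prove the properties we need directly.

\begin{lemma}
\label{properties}
The ring $R$ is finitely generated and normal of dimension $4$.
The variety $V=\Spec R$ has the following properties.

(1) The locus $V_0=\{y_0=y_1=0\}$ has dimension $2$. At each point of
$V_0-\{0\}$, one of the functions $e_{\pm\rho_i}$ is nonzero.

(2) For each $i$, the group $\mu_{h_i}\subset G_m$ fixes a point of $V-\{0\}$.

(3) The open set $V-V_0$ is smooth. The canonical module of $R$ is freely
generated by
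$$\omega=dy_0\wedge dy_1\wedge\dlog\chi^{(1,0)}\wedge\dlog\chi^{(0,1)},$$
which is $\iota$-invariant of degree $2$.

(4) The fixed locus of $\iota$ has dimension at most $2$.

(5) For every Weil divisor $\Gamma$ on $V$, the divisor
$\Gamma+\iota^*\Gamma$ is principal.
\end{lemma}

\begin{proof}
By \eqref{product}, we have $e_{\lambda}e_{\mu}=e_{\lambda+\mu}$ if $\lambda$
and $\mu$ lie in a common chamber, and $e_{\lambda}e_{\mu}\in(y_0,y_1)R$
otherwise. The lattice points in a chamber form a finitely generated monoid,
so $R$ is finitely generated. It has the same fraction field as $A[M]$, hence
dimension 4. Each linear factor $\ell$ of $g_i$ gives a valuation
$$\sum_{\lambda}f_{\lambda}\chi^{\lambda}\longmapsto
\min_{\lambda}\big(\ord_{\ell}(f_{\lambda})+\alpha_i(\lambda)\big).$$
The ring $R$ consists of the elements of $A[M]$ on which all these
valuations are nonnegative. So $R$ is normal.

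Each $e_{\lambda}$ with $\lambda\neq 0$ has a power which is a nonconstant
monomial in the functions $e_{\pm\rho_i}$. At a point of $V_0$, at most two
of those functions are nonzero. So $\dim V_0\leq 2$, with equality because
$V_0$ is defined by two equations. This proves (1).

For (2), send $y_0$ and $y_1$ to 0, send $e_{m\rho_i}$ to 1 for all $m\geq 0$,
and send every other $e_{\lambda}$ to 0. This is a ring homomorphism
$R\to\C$, because the ray through $\rho_i$ is a face of each chamber
containing it. The resulting point is fixed by $\mu_{h_i}$, since
$\deg e_{m\rho_i}=mh_i$.

For (3), let $g_i=\ell\ell'$ be a factorization into linear forms. Let $A'$ be
obtained from $A$ by inverting $(\prod_l g_l)/\ell$.
As $\ell$ varies, the open sets $\Spec A'$ cover $\Spec A-\{0\}$. The vectors
$(0,1)$ and $\rho_i$ form a basis of $M$, on which $\alpha_i$ takes the values
1 and 0. Setting $u=\chi^{(0,1)}$, $u'=\ell/u$, and $w=\chi^{\rho_i}$, we get
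\begin{equation}
\label{chart}
R\otimes_A A'=A'[u,u',w^{\pm 1}]/(uu'-\ell).
\end{equation}
This is the coordinate ring of an open subset of affine 4-space with coordinates
$u,u',\ell',w$. There $\omega$ is a nonzero constant times
$du\wedge du'\wedge d\ell'\wedge \dlog w$. So $V-V_0$ is smooth, and $\omega$
generates its canonical bundle. Since $V_0$ has codimension 2, $\omega$
generates the canonical module. Each $\chi^{\lambda}$ is homogeneous, so
$\omega$ has degree 2. Finally,
\begin{equation}
\label{iota}
\iota(\chi^{\lambda})=\chi^{-\lambda}\prod_l g_l^{\alpha_l(\lambda)},
\end{equation}
and therefore $\iota^*\omega=(-1)^2\omega=\omega$.

On the fixed locus of $\iota$, the function $e_{\lambda}^2$ agrees with
$e_{\lambda}e_{-\lambda}\in A$. So that locus is finite over $\Spec A$,
proving (4).

Inverting all the forms $g_i$ turns $R$ into a localization of $A[M]$, which is
factorial. Hence the class group of $V$ is generated by the components of the
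divisors $\dv(\ell)$, for the linear factors $\ell$ of the forms $g_i$.
By \eqref{chart} and (1), $\dv(\ell)$ is the sum of two prime divisors,
the closures of $\{u=0\}$ and $\{u'=0\}$. By \eqref{iota}, $\iota(u)$ is $u'$
times a unit of $A'$. So $\iota$ exchanges these two divisors,
and (5) follows.
\end{proof}

We also need to know that the numbers $h_i$ have a large least common
multiple. The following argument is a form of Oon's method for quadratic
sequences \cite{Oon}.

\begin{lemma}
\label{lcm}
Let $L=\lcm(h_0,\ldots,h_N)$. Then $L>e^{N-1}\sqrt{N}$.
If $N\geq 21$, then $L>2^{N-1}(D+2)$.
\end{lemma}

\begin{proof}
Let $\theta=\sqrt{-N(N+1)}$, so that $h_i=(i+\theta)(i-\theta)$.
Then $L/(i+\theta)$ lies in $\Z[\theta]$ for $0\leq i\leq N$.
By partial fractions,
$$\frac{L\cdot N!}{\theta(\theta+1)\cdots(\theta+N)}
=\sum_{i=0}^N(-1)^i\binom{N}{i}\frac{L}{i+\theta}.$$
This is a nonzero element of $\Z[\theta]$, so its absolute value is at least 1.
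Using $|i+\theta|>N$ and $N!\leq e^{1-N}N^{N+1/2}$, we get
$L>N^{N+1}/N!\geq e^{N-1}\sqrt{N}$.

It remains to check that $(e/2)^{N-1}\sqrt{N}>4N^2+2N+2$ for $N\geq 21$.
For $N=21$, the left side exceeds 2100 and the right side is 1808.
Each further step multiplies the left side by more than $e/2$ and
the right side by less than $(22/21)^2<e/2$.
\end{proof}

\section{Klt Fano 3-folds with large Cartier index}

The ring $R$ by itself gives our examples in dimension 3.

\begin{theorem}
\label{threefold}
Let $N\geq 21$, and let $X=\Proj R^{\iota}$ for the ring $R$ of
section \ref{ring}. Then $X$ is a $\Q$-factorial Fano 3-fold of Picard
number one with $1/(2N^2+N)$-lc singularities. Its Cartier index is greater
than $2^{N-2}$, and every ample Cartier divisor $H$ on $X$ has
$H^3>2^{3(N-2)}$.
\end{theorem}

Given $0<\epsilon\leq 1/903$, take the largest $N$ with
$2N^2+N\leq 1/\epsilon$. Then $N>(2\epsilon)^{-1/2}-2$. So $X$ is
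$\epsilon$-lc, and its Cartier index and its degree in every projective
embedding exceed $2^{(2\epsilon)^{-1/2}-4}$.

\begin{proof}
By Lemma \ref{properties}, the ring $S=R$ satisfies assumptions (A) and (B) with
$\kappa=2$, $\Omega=\omega$, and $q=2$. It also satisfies the hypothesis of
Lemma \ref{divisors}. So $X$ is $\Q$-factorial of Picard number one,
and $-K_X$ is ample.

Suppose that $g=(e^{2\pi\sqrt{-1}t},1)$ or $(e^{2\pi\sqrt{-1}t},\iota)$ fixes
a point $p\neq 0$, with $0<t<1$. Then $y_0$ and $y_1$ vanish at $p$, and so some
$e_{\pm\rho_i}$ does not. Since $g^2\in G_m$ fixes $p$, the number $2th_i$ is a
positive integer. Therefore $t\geq 1/D$. The form $\omega$ is $y_0y_1$ times
a logarithmic form. So Lemma \ref{discrepancy} gives
$$a(E,X)\geq \min(1,2/D)=1/(2N^2+N)$$
for every exceptional divisor $E$.

By Lemmas \ref{divisors} and \ref{properties}(2), the Cartier index is
at least $L/4$, and every ample Cartier divisor $H$ is numerically equivalent to
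$(m/2)O(1)$ with $m\geq L$. The invariants
\begin{equation}
\label{invariants}
y_0,\quad y_1,\quad e_{\rho_0}+e_{-\rho_0},\quad e_{\rho_1}+e_{-\rho_1}
\end{equation}
are algebraically independent. Indeed, $y_0,y_1,e_{\rho_0},e_{\rho_1}$ are
independent, and $e_{\lambda}$ is integral over $A[e_{\lambda}+e_{-\lambda}]$
because $e_{\lambda}e_{-\lambda}\in A$. The degrees in \eqref{invariants}
are at most $D$, and so $H^3\geq (L/(2D))^3$ by \eqref{volume}.
Lemma \ref{lcm} completes the proof.
\end{proof}

\section{Terminal Fano varieties with large Cartier index}

We now pass from the 3-folds above to terminal varieties,
at the cost of about $\log_2\log_2 N$ extra dimensions.

Sylvester's sequence $2,3,7,43,1807,\ldots$ is defined by $s_0=2$ and
$s_j=s_0\cdots s_{j-1}+1$. For $j\geq 4$, set $N=(s_{j-1}-1)/2$. Then
the number $D=2N(2N+1)$ of section \ref{ring} is equal to $s_0\cdots s_{j-1}$,
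and induction on $j$ gives
\begin{equation}
\label{sylvester}
\sum_{i=0}^{j-1}\frac{1}{s_i}=1-\frac{1}{D}.
\end{equation}
We have $N=21$ for $j=4$, and increasing $j$ by one replaces $N$ by $N(2N+1)$.
It follows that
\begin{equation}
\label{growth}
N-2\geq 2^{2^{j-2}}.
\end{equation}

\begin{theorem}
\label{terminal}
Let $n\geq 8$, $j=n-4$, and $N=(s_{j-1}-1)/2$. Let $R$ be the ring of
section \ref{ring}, and let
$$S=R[z,x_0,\ldots,x_{j-1}],\qquad \deg z=1,\quad \deg x_i=D/s_i.$$
Extend $\iota$ to $S$ by $\iota(z)=-z$ and $\iota(x_i)=x_i$. Then
$X=\Proj S^{\iota}$ is a $\Q$-factorial terminal Fano $n$-fold of Picard
number one. Its Cartier index $r$ satisfies
$$r\geq\frac{L}{2(D+2)}>2^{N-2}\geq 2^{2^{2^{n-6}}},$$
and every ample Cartier divisor $H$ on $X$ has $H^n>2^{n(N-2)}$.
\end{theorem}

For $n=8$, we have $N=21$, and the variables $x_i$ have degrees
$903,602,258,42$. The proof shows that $3616r$ is divisible by each of
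$462,463,466,471,\ldots,903$, which gives $r>10^{50}$.
For $n=9$, we have $N=903$, and the first inequality
of Lemma \ref{lcm} gives $r>10^{386}$.

\begin{proof}
The ring $S$ is normal of dimension $4+1+j=n+1$. The fixed locus of $\iota$
is the product of its fixed locus in $V$, the point $z=0$, and the affine
space with coordinates $x_i$. So assumption (A) holds with $\kappa=3$,
by Lemma \ref{properties}. Assumption (B) holds for
$$\Omega=\omega\wedge dz\wedge dx_0\wedge\cdots\wedge dx_{j-1},$$
which has degree $q=2+1+(D-1)=D+2$ by \eqref{sylvester}. Adjoining variables
does not change the class group, and so the hypothesis of Lemma \ref{divisors}
follows from Lemma \ref{properties}(5). Thus $X$ is $\Q$-factorial of
Picard number one, and $-K_X$ is ample.

To prove that $X$ is terminal, we use a standard property of Sylvester's
sequence.

\begin{lemma}
\label{age}
For every real number $t\geq 1/D$, we have
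$\sum_{i=0}^{j-1}\{tD/s_i\}\geq 1-t$.
\end{lemma}

\begin{proof}
Let $k=\lfloor tD\rfloor\geq 1$. By \eqref{sylvester}, the integer
$\sum_i\lfloor tD/s_i\rfloor=\sum_i\lfloor k/s_i\rfloor$ is less than $k$.
So it is at most $tD-1$. Subtract this from $\sum_i tD/s_i=tD-t$.
\end{proof}

Now let $E$ be an exceptional divisor over $X$. The form $\Omega$ is
$y_0y_1x_0\cdots x_{j-1}z$ times a logarithmic form. So we can apply
Lemma \ref{discrepancy} to the invariants $y_0,y_1,x_0,\ldots,x_{j-1}$.
In case (1) of that lemma, $a(E,X)\geq 3/2$.

In case (2), an element $g\in G$ with $G_m$-component
$e^{2\pi\sqrt{-1}t}\neq 1$ fixes a point $p\neq 0$. Then $y_0$ and $y_1$
vanish at $p$. By Lemma \ref{properties}(1), one of the functions
$e_{\pm\rho_i}$, $z$, $x_i$ is nonzero at $p$. Its degree $d$ is at most $D/2$.
Since $g^2\in G_m$ fixes $p$, the number $2td$ is a positive integer,
and so $t\geq 1/D$. By Lemma \ref{age},
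$$a(E,X)\geq 2t+\sum_{i=0}^{j-1}\{tD/s_i\}\geq 1+t>1.$$
Therefore $X$ is terminal.

Finally, $V$ sits in $\Spec S$ as the locus $z=x_0=\cdots=x_{j-1}=0$.
So each group $\mu_{h_i}$ fixes a point of $\Spec S-\{0\}$.
By Lemma \ref{divisors}, $L$ divides $2(D+2)r$, and every ample Cartier
divisor $H$ is numerically equivalent to $(m/2)O(1)$ with $m\geq L$.
The elements \eqref{invariants}, together with $z^2,x_0,\ldots,x_{j-1}$,
are $n+1$ algebraically independent invariants of degree at most $D$.
So $H^n\geq (L/(2D))^n$ by \eqref{volume}. The stated bounds follow from
Lemma \ref{lcm} and \eqref{growth}.
\end{proof}

\section{The largest Cartier index of a canonical toric Fano variety}

Toric Fano varieties with canonical singularities are bounded by a theorem of
A.~Borisov and L.~Borisov \cite{BB}. In that setting
we can determine the order of growth of the Cartier index.

\begin{theorem}
\label{toric}
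Let $r_n$ be the largest Cartier index of a toric Fano $n$-fold with
canonical singularities. For $n\geq 6$,
$$n-4<\log_2\log_2\log_2 r_n\leq n+\log_2 n+O(1).$$
\end{theorem}

\begin{proof}
These varieties are given by the fans over the faces of lattice polytopes
$Q\subset\R^n$ whose only interior lattice point is the origin.
For each facet $F$ of $Q$, let $\psi_F$ be the linear function equal to 1
on $F$, and let $r_F$ be the least positive integer such that $r_F\psi_F$ is
integral. The Cartier index is the least common multiple
of the numbers $r_F$.

The convex hull of $F$ and the origin has volume at least $r_F/n!$. Lagarias and
Ziegler proved that a lattice polytope in $\R^n$ with exactly one interior
lattice point has volume at most $14^{n2^{n+1}}$ \cite[Theorem 1]{LZ}.
So each $r_F$ is at most $B=n!\,14^{n2^{n+1}}$. Hence $r_n\leq B!\leq B^B$,
which gives the upper bound.

For the lower bound, let $j=n-2$ and $N=(s_{j-1}-1)/2$. Let $P$ be the
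Minkowski sum of the segments $[-\alpha_i,\alpha_i]$, for $-N\leq i\leq N$,
in the plane dual to $M$. This is a lattice polygon
with support function $\varphi$. It is contained in $[-D,D]^2$,
since $\varphi(1,0)=N(N+1)$ and $\varphi(0,1)=2N+1$. For each $i$, it has an edge
parallel to $\alpha_i$ on which $\rho_i$ takes its maximum value $h_i$.

Let $a=(D/s_0,\ldots,D/s_{j-1})$. Let $Q\subset\R^j\times\R^2$ be the convex
hull of the $j$ standard basis vectors of $\R^j$ and the polygon
$\{-a\}\times P$. This is the join of a simplex and a polygon. Its interior
consists of the points
$$(\sigma-ta,\;t\zeta),\qquad \sigma_i>0,\quad t>0,\quad
t+\textstyle\sum_i\sigma_i=1,$$
with $\zeta$ in the interior of $P$. We get the origin by taking $t=1/D$,
$\sigma_i=1/s_i$, and $\zeta=0$.

Suppose that such a point $(m,t\zeta)$ is integral. By \eqref{sylvester},
$\sum_i m_i=1-tD$. So $k=tD$ is a positive integer. Since $s_im_i>-k$, we have
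$m_i\geq -(k-1)/s_i$. Summing over $i$ gives
$$-(k-1)\geq -(k-1)(1-1/D),$$
and so $k=1$. The integers $m_i$ are then nonnegative with sum zero,
so $m=0$. Also $t\zeta=\zeta/D$ lies in $(-1,1)^2$, and so it is zero.
Thus $Q$ defines a canonical toric Fano variety.

The join of the simplex with the $i$th edge described above is a facet $F$
of $Q$, with
$$\psi_F(m,\nu)=\sum_{l=0}^{j-1} m_l+\frac{D}{h_i}\langle\nu,\rho_i\rangle.$$
So $h_i$ divides $Dr_F$, and the Cartier index is at least $L/D$.
By Lemma \ref{lcm} and \eqref{growth}, this is greater than
$2^{2^{2^{n-4}}}$.
\end{proof}

\end{document}
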